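\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}\newcommand{\J}{\mathbb J}
\newcommand{\e}{\varepsilon}\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\mA}{\mathcal A}\newcommand{\mD}{\mathcal D}\newcommand{\mE}{\mathcal E}
\newcommand{\mH}{\mathcal H}\newcommand{\mI}{\mathcal I}\newcommand{\mK}{\mathcal K}
\newcommand{\mL}{\mathcal L}\newcommand{\mR}{\mathcal R}\newcommand{\mT}{\mathcal T}
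\newcommand{\sg}{\mathsf g}
\DeclareMathOperator{\Op}{Op}\DeclareMathOperator{\diag}{diag}

\title{Almost global existence for many three-dimensional periodic\\ gravity water waves in arbitrary depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent\emph{Abstract}.
We study three-dimensional irrotational water waves under gravity, without surface tension, over a two-dimensional flat torus. For initial data of size $\e$ in Sobolev class, the best known lifespan is of order $\e^{-2}$. At higher orders there are resonances that no choice of the depth or of the torus removes.

For every depth, finite or infinite, for almost every torus and for every $N$, we prove the lower bound $\e^{-N}$ for the lifespan, under explicit nonresonance conditions on the initial datum. These conditions hold for most values of two Fourier coefficients of the datum, whatever the other coefficients are. The proof combines a normal form for the low frequencies and a surface particle with the conservation of wave action at high frequencies.
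\end{small}

\begin{footnotesize}\tableofcontents\end{footnotesize}

\section{Introduction}

Let $e_1,e_2$ be a basis of $\R^2$, let $\Gamma:=\Z e_1+\Z e_2$, and let $\T^2_\Gamma$ be the flat torus whose characters are $e^{ik\cdot x}$, $k\in\Gamma$. An ideal irrotational fluid lies between a flat bottom at depth $h\in(0,\infty]$ and the graph of a function $\eta(t,x)$, $x\in\T^2_\Gamma$. With gravity normalized to $1$, its motion is described by the system of Zakharov \cite{Za68} and Craig--Sulem \cite{CS},
\begin{equation}\label{WW}
\pa_t\eta=G(\eta)\psi,\qquad
\pa_t\psi=-\eta-\tfrac12|\nabla\psi|^2+\tfrac12(1+|\nabla\eta|^2)B^2 .
\end{equation}
Here $\psi$ is the trace of the velocity potential, $G(\eta)$ is the Dirichlet--Neumann operator, and
\[
B:=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V:=\nabla\psi-B\nabla\eta
\]
are the vertical and horizontal velocity at the surface. We ask how long a solution with initial datum of size $\e$ remains regular.

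The local theory \cite{La05,ABZ} gives a time of order $\e^{-1}$. On $\R^2$, dispersion makes small solutions global (Germain--Masmoudi--Shatah \cite{GMS}, Wu \cite{Wu}; for nonlocalized data see Ifrim--Pineau--Tataru \cite{IPT}). On a two-dimensional torus, to our knowledge, the best bound is $\e^{-2}$, which follows in infinite depth from \cite{Wu} and from Zheng \cite{Zh}. With surface tension, Ionescu--Pusateri \cite{IP} reached $\e^{-5/3+}$ and Feola--Montalto--Murgante \cite{FMM} reached $\e^{-2}$. Longer times are known for special solutions, such as the steady waves of Iooss--Plotnikov \cite{IoPl} and the quasi-periodic traveling waves of Feola--Montalto--Terracina \cite{FMT}.

More is known when the surface is a curve. Berti--Feola--Pusateri \cite{BFP} proved the bound $\e^{-3}$ for all small gravity waves in deep water, and random data on large circles are treated by Deng--Ionescu--Pusateri \cite{DIP}. For almost every value of the surface tension, the bound $\e^{-N}$ for all $N$ (``almost global existence'') is due to Berti--Delort \cite{BD} and Berti--Maspero--Murgante \cite{BMM}.

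In this paper we prove almost global existence for \eqref{WW}, for most small data. There are three obstacles.
\begin{itemize}
\item The transport term $V\cdot\nabla$ has order $1$, while the linear dispersion has order $\frac12$. Stretching of the surface by the flow can therefore make high norms grow exponentially; compare \cite{LMMT}, where this happens for plane waves with vorticity.
\item The linear frequencies $\om_k:=(|k|\tanh(h|k|))^{1/2}$ accumulate, so the small divisors cause a loss of derivatives.
\item The parameters $h,\Gamma$ do not remove the resonances. One always has $\om_k=\om_{-k}$. Moreover, parallel wave vectors give exact resonances if $h=\infty$, and exponentially small divisors if $h<\infty$.
\end{itemize}

Our starting point is the idea used by Baldi and Haus \cite{BH} for the Kirchhoff equation. The first normal form corrects the frequencies by linear functions of the actions. If the corrected frequencies \emph{of the initial datum} are nonresonant, then the resonant terms average out, the actions hardly move, and the nonresonance persists. For semilinear equations, the use of the datum as a parameter goes back to Bourgain \cite{Bou}; it is developed by Bernier--Faou--Gr\'ebert \cite{BFG} and, on generic flat tori, by Bernier--Camps \cite{BC}. We apply the idea to the frequencies seen by a fluid particle on the surface, so that one set of conditions controls both the waves and the stretching.

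\subsection{Main result}

We write $u=(\eta,\psi)$. The mean of $\eta$ is conserved and $\psi$ matters only up to a constant. We therefore take both with zero mean, and remove the mean from the second equation in \eqref{WW}. The norm of $H^s$, for functions or pairs, is $\|\cdot\|_s$, and integrals are normalized by the area of the torus. For $k\in\Gamma\setminus\{0\}$ put
\[
z_k=z_k(u):=\tfrac1{\sqrt2}\big(\om_k^{-1/2}\hat\eta_k+i\,\om_k^{1/2}\hat\psi_k\big),\qquad I_k:=|z_k|^2 .
\]
Let $\frac12\sum A_{kj}I_kI_j$, with $A_{kj}=A_{jk}$, be the part of the quartic Birkhoff normal form that depends only on the actions; see \eqref{defQ} and the explicit formulas \eqref{Agen}, \eqref{Adeep}. Define
\begin{equation}\label{defOm}
c_j:=\Big(\om_j^2+\frac{|j|^2}{\om_j^2}\Big)j,\qquad
M_{kj}:=A_{kj}-k\cdot c_j,\qquad
\Om_k(u):=\om_k+\sum_jM_{kj}|z_j(u)|^2 .
\end{equation}
The $M_{kj}$ grow polynomially, so the series converges for $u\in H^s$ with $s$ large. Let $\Gamma_K:=\{k\in\Gamma:0<|k|\le K\}$ and
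\[
\mI(d,K):=\Big\{\ell\in\Z^{\Gamma_K}:0<\sum_k|\ell_k|\le d\Big\}.
\]
Finally, given a pair $f$ and $\zeta\in\C^2$, let $f_\zeta$ be the pair with $(z_{e_1},z_{e_2})=\zeta$ and with all the other $z_k$ equal to those of $f$.

\begin{theorem}\label{thm:main}
Let $0<h\le\infty$. For almost every basis $(e_1,e_2)$, and for all $N,r\in\N$, there exist $d,s\in\N$ and $\delta,\e_0,C>0$ such that the following holds for $0<\e\le\e_0$.

$(i)$ Assume that $\|u_0\|_s\le\e$ and
\begin{equation}\label{nonres}
|\ell\cdot\Om(u_0)|\ge\e^{9/4}\qquad\forall\,\ell\in\mI(d,\e^{-\delta}).
\end{equation}
Then the solution of \eqref{WW} with $u(0)=u_0$ exists for $|t|\le\e^{-N}$, is continuous with values in $H^r$, and is smooth if $u_0$ is smooth. For these times
\begin{equation}\label{concl}
\|u(t)\|_r\le C\e,\qquad
\sup_k\,\la k\ra^r\,\big||z_k(u(t))|-|z_k(u_0)|\big|\le\e^{5/4}.
\end{equation}

$(ii)$ For every $f\in H^s$, the set of $\zeta\in\C^2$ such that $\|f_\zeta\|_s\le1$ and $u_0=\e f_\zeta$ violates \eqref{nonres} has Lebesgue measure at most $\e^{1/5}$.
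\end{theorem}

Let $T_*(u_0)$ be the lifespan of the smooth solution with datum $u_0$.

\begin{corollary}\label{cor}
Let $h,e_1,e_2$ be as in Theorem \ref{thm:main}.

$(a)$ Let $f$ be a random $C^\infty$ pair such that $(z_{e_1},z_{e_2})$, conditioned on the other coefficients, has an absolutely continuous law. Then, for every $N$, the probability that $T_*(\e f)\ge\e^{-N}$ tends to $1$ as $\e\to0$.

$(b)$ Let $h=\infty$. For every $f\in C^\infty$ and almost every $\zeta\in\C^2$, one has $\e^NT_*(\e f_\zeta)\to\infty$ as $\e\to0$, for all $N$.
\end{corollary}

\subsection{Nonresonance condition}

\begin{remark}(\emph{Meaning of the frequencies}).
The sum $\sum_jA_{kj}I_j$ is the frequency shift of the wave $k$, first computed by Longuet-Higgins and Phillips \cite{LHP}. The vector $\sum_jc_jI_j$ is the Stokes drift at the surface. Thus $\Om_k$ is the frequency of the wave $k$ measured by a drifting particle. For this reason \eqref{nonres} is also required when the momentum $\sum\ell_kk$ is not zero.
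\end{remark}

\begin{remark}(\emph{Oblique waves}).
Part $(ii)$ rests on a three-dimensional effect. If $h=\infty$, $k$ is parallel to $j$ and $|k|>|j|$, the normal form in \cite{BFP} gives $M_{kj}=0$: a long wave does not detune shorter parallel waves. In contrast, Lemma \ref{lem:twist} shows that it detunes every combination containing an oblique wave. Hence two amplitudes suffice, and nothing but regularity is asked of the remaining ones. In particular, Corollary \ref{cor}$(a)$ covers independent complex Gaussian coefficients with any rapidly decreasing variances that are positive at $e_1,e_2$.
\end{remark}

\begin{remark}(\emph{Limits of the result}).
The theorem says nothing about data violating \eqref{nonres}. It does not cover rectangular tori, which have additional resonances. The smallness in \eqref{concl} is obtained in a weaker norm than that of the datum.
\end{remark}

\subsection{Strategy of the proof}

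In Section \ref{sec:low} we truncate \eqref{WW} at frequency $K=\e^{-\delta}$ and add the position of a surface particle as a Hamiltonian degree of freedom. Under \eqref{nonres} this system is integrable up to an error of arbitrarily high order near the initial actions. We obtain an approximate solution $v$ whose linearized flow and particle flow grow at most polynomially (Proposition \ref{prop:key}).

In Section \ref{sec:back} we compare $u$ with $v$. At high frequencies we use no small divisors. The linearized equation has an adiabatic invariant to all orders, the wave action of Bretherton and Garrett \cite{BG}. Together with the information on the low frequencies, it shows that $u-v$ is smaller than a large power of $\e$ in a weak norm. A weight transported by the particle flow shows that a high norm of $u$ is bounded by a fixed power of $1/\e$. Interpolation closes the argument.

The arithmetic properties of $\om_k$ and $M_{kj}$ are proved in the appendix, Section \ref{sec:app}.

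\section{Time evolution of the low frequencies}\label{sec:low}

\textbf{Notation.} Constants may depend on $h,\Gamma,N,r$. We set
\[
T:=\e^{-N},\qquad K:=\e^{-\delta},\qquad K_0:=\e^{-\delta_0},\qquad0<\delta_0\le\delta/2 .
\]
The parameters are chosen in the order $d,\delta,\delta_0,s,\e_0$. We write $a\lesssim b$ if $a\le K^Cb$ with $C$ depending only on $h,\Gamma,N$. This notation is used finitely many times, and $\delta$ is so small that all these factors $K^C$ are at most $\e^{-1/100}$. A quantity is \emph{negligible} if it is $O(\e^p)$ for every $p$. We denote by $\Pi_K$ the Fourier projection on $\Gamma_K$, by $E_K$ its range, and by $\tau_y$ the translation by $y$. We treat positive times; negative times are handled in the same way.

Write \eqref{WW} as $\pa_tu=F(u)$. We use the following standard facts. In the references they are stated on $\R^2$ or on the square torus; the shape of the lattice plays no role in their proofs.
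\begin{itemize}
\item[(F1)] The maps $F,B,V$ are bounded and analytic from a complex ball around $0$ in $H^{7/2}$ to $H^{5/2}$, and commute with translations (\cite[Appendix A]{La13}, \cite{BMV}). Differentiating in $x$, it follows that on a smaller ball they are smooth from $H^\sigma$ to $H^{\sigma-1}$ for $\sigma\in\frac72+\N$, with derivatives bounded on bounded sets.
\item[(F2)] $G'(\eta)[\dot\eta]\psi=-G(\eta)(B\dot\eta)-\nabla\cdot(V\dot\eta)$, see \cite{La05}.
\item[(F3)] If $\eta(t,x)$ is smooth, and small in $H^{7/2}$, then $G(\eta)$ is a symmetric classical pseudodifferential operator of order one, with principal symbol $\lambda:=((1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2)^{1/2}$. Each seminorm of its symbol, and of the time derivatives of the symbol, is controlled by finitely many derivatives of $\eta$ (see \cite{La13,AM}).
\item[(F4)] There are $\sigma_1,c_1>0$ such that smooth data with $\|u_0\|_{\sigma_1}<c_1$ have a smooth local solution, which can be continued as long as $\|u(t)\|_{\sigma_1}\le c_1$. Solutions in $C_tH^{\sigma_1}$ obeying this bound are unique (\cite{La05,ABZ,dP}).
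\end{itemize}

\subsection{The quartic normal form}

System \eqref{WW} is $\dot z_k=-i\pa_{\bar z_k}H$, where $H=\frac12\int(\psi G(\eta)\psi+\eta^2)=H_2+H_3+H_4+\dots$ and $H_2=\om\cdot I$. We denote by $\{f,g\}$ the derivative of $f$ along the Hamiltonian vector field $X_g$. The \emph{divisor} of a monomial $z^\alpha\bar z^\beta$ is $\ell\cdot\om$, where $\ell:=\alpha-\beta$. The monomials of $H$ satisfy $\sum\ell_kk=0$.

The function $\varrho\mapsto(\varrho\tanh h\varrho)^{1/2}$ is increasing, strictly concave, and zero at zero. Hence
\begin{equation}\label{three}
\om_k+\om_j-\om_{k+j}\ge c>0\qquad\forall\,k,j\in\Gamma\setminus\{0\},
\end{equation}
and all cubic divisors are bounded away from zero. Define the formal series $\chi,Q$ by
\begin{equation}\label{defQ}
\{H_2,\chi\}+H_3=0,\qquad Q:=H_4+\tfrac12\{H_3,\chi\}.
\end{equation}
Each coefficient of $Q$ is a finite sum, bounded by a fixed power of the largest wave vector. The monomials of $Q$ with $\ell=0$ form $\frac12\sum A_{kj}I_kI_j$.

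\begin{proposition}\label{prop:arith}
Let $0<h\le\infty$. For almost every basis there are constants $C,C_d$ such that, for all $K\ge2$ and $d\in\N$:
\begin{itemize}
\item[$(a)$] $|\om_k-\om_j|\ge K^{-C}$ for $k,j\in\Gamma_K$, $k\ne\pm j$;
\item[$(b)$] a monomial of $Q$ with wave vectors in $\Gamma_K$ and $\ell\ne0$ has a coefficient of modulus at most $K^C|\ell\cdot\om|$;
\item[$(c)$] $\max_{j\in\{e_1,e_2\}}|\sum_k\ell_kM_{kj}|\ge K^{-C_d}$ for all $\ell\in\mI(d,K)$;
\item[$(d)$] if $h=\infty$ and $\ell\in\mI(d,K)$, then either $\ell\cdot\om=0$ or $|\ell\cdot\om|\ge K^{-C_d}$.
\end{itemize}
\end{proposition}

The proof is in Section \ref{sec:app}. From now on we fix such a basis.

\subsection{Effective dynamics of waves and particles}

A plain truncation of $H$ would change $Q$ near the cutoff. To prevent this, set
\[
H^K:=H|_{E_K}+R,\qquad R:=\tfrac12\{H_3,\chi\}|_{E_K}-\tfrac12\{H_3|_{E_K},\chi|_{E_K}\}.
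\]
Then \eqref{defQ}, applied to $H^K$ on $E_K$, gives exactly $Q|_{E_K}$. The terms of $R$ come from contracting a wave vector $\pm k_1\pm k_2=\pm k_3\pm k_4$ of length greater than $K$. Hence
\begin{equation}\label{twohigh}
\text{each monomial of $R$ has two factors with wave vectors longer than $K/2$.}
\end{equation}
The \emph{effective system} is the Hamiltonian system of $H^K$,
\begin{equation}\label{eff}
\pa_tv=\Pi_KF(v)+X_R(v),\qquad v\in E_K .
\end{equation}

\begin{proposition}\label{prop:key}
There is $d=d(N)$ with the following property, for $\delta$ and $\e$ small. Let $v_0\in E_{K_0}$ satisfy $\|v_0\|_1\le\e$ and
\begin{equation}\label{nonres2}
|\ell\cdot\Om(v_0)|\ge\tfrac12\e^{9/4}\qquad\forall\,\ell\in\mI(d,K).
\end{equation}
Then the solution $v$ of \eqref{eff} with $v(0)=v_0$ exists on $[0,T]$, and for all $t,t'\in[0,T]$:
\begin{itemize}
\item[$(i)$] $|z_k(v(t))|\le C\e\,e^{-|k|/K_0}$ and $\big||z_k(v(t))|-|z_k(v_0)|\big|\le\e^{4/3}$;
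\item[$(ii)$] if $g$ is a complex solution of \eqref{eff} linearized at $v$, with $g(t)=g_0e^{ik\cdot x}$, $g_0\in\C^2$, $|g_0|=1$, then $|\hat g_j(t')|\le CTK^{1/2}e^{-|j-k|/K_0}$;
\item[$(iii)$] the flow $\phi^v_{t,t'}$ of $\dot x=V(v(t))(x)$, from time $t'$ to time $t$, satisfies $|\nabla\phi^v_{t,t'}|\le CT$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: adding a particle.} Introduce canonical variables $(x,\xi)\in\T^2_\Gamma\times\R^2$ and the Hamiltonian
\[
\mH:=H^K(v)+\xi\cdot V(v)(x).
\]
The set $\{\xi=0\}$ is invariant, and on it the equations are \eqref{eff} and $\dot x=V(v)(x)$. We treat $z_k^+:=z_k$ and $z_k^-:=\bar z_k$ as independent complex variables, with $I_k=z_k^+z_k^-$ and $\tau_yz_k^\pm=e^{\pm ik\cdot y}z_k^\pm$. Call a function \emph{admissible} if it is a convergent sum of monomials
\begin{equation}\label{mono}
z^\alpha\bar z^\beta\xi^\gamma e^{ip\cdot x},\qquad p=\sum_k\ell_kk,\quad\ell=\alpha-\beta,\qquad\text{with $p=0$ if $\gamma=0$.}
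\end{equation}
The function $\mH$ is admissible, and so is the bracket of two admissible functions. The flow of an admissible function preserves $\{\xi=0\}$. On this set its $z$-component is independent of $x$ and commutes with translations. We give \eqref{mono} the degree $|\alpha|+|\beta|+2|\gamma|$, and write $\mH=\om\cdot I+\sum_{n\ge3}\mH_n$ accordingly.

\emph{Step 2: degrees three and four.} The divisors in $\mH_3$ are cubic divisors or $\pm\om_k$. So $\{\om\cdot I,\chi_3\}+\mH_3=0$ has an admissible solution $\chi_3$ with coefficients $\lesssim1$. Consider $\widetilde Q:=\mH_4+\frac12\{\mH_3,\chi_3\}$. Its part independent of $\xi$ is $Q|_{E_K}$, and its part quadratic in $\xi$ is a form $Z_0(\xi)$ with constant coefficients.

In the part linear in $\xi$, Proposition \ref{prop:arith}$(a)$ bounds all divisors from below, except those of $\xi_iI_j$ and $\xi_iz_j\bar z_{-j}e^{2ij\cdot x}$. The latter monomials do not occur. Indeed, the anti-symplectic involution $(\eta,\psi,x,\xi)\mapsto(\eta,-\psi,x,-\xi)$ preserves $\mH$, changes the sign of $\chi_3$, and so preserves $\widetilde Q$. It sends $z_j$ to $\bar z_{-j}$, and therefore changes the sign of these monomials.

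To find the coefficient of $\xi I_j$, take the single wave
\begin{equation}\label{wave}
\eta=\mathsf a\cos\theta,\qquad\psi=\mathsf a\,\om_j^{-1}\sin\theta,\qquad \mathsf a^2=2\om_jI_j,\quad\theta=j\cdot x+\arg z_j .
\end{equation}
The quadratic part $-(G(0)\psi)\nabla\eta$ of $V$ has mean $\om_j^2I_jj$. The linear part is $V_1=\mathsf a\om_j^{-1}j\cos\theta$, and the corresponding term of $\chi_3$ is $\xi\cdot b$ with $b=-\mathsf a\om_j^{-2}j\sin\theta$. Their bracket in $(x,\xi)$ contributes $\frac12(b\cdot\nabla V_1-V_1\cdot\nabla b)=|j|^2\om_j^{-2}I_jj$. Brackets with $H_3$ or $\chi$ do not contribute, since they would contract the wave vector $0$. So the coefficient is the vector $c_j$ in \eqref{defOm}.

By Proposition \ref{prop:arith}$(a),(b)$, there is an admissible $\chi_4$ with coefficients $\lesssim1$ such that
\[
\{\om\cdot I,\chi_4\}+\widetilde Q=Z(I,\xi):=\tfrac12\sum_{k,j\in\Gamma_K}A_{kj}I_kI_j+\sum_{j\in\Gamma_K}\xi\cdot c_j\,I_j+Z_0(\xi).
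\]

Now replace $(z,\xi,\mH)$ by $(\e z,\e^2\xi,\e^{-2}\mH)$. Let $z^0,I^0$ be the rescaled datum and its actions, and fix a constant $\varrho\ge1$ with $|z^0_k|\le\varrho/3$. On $\{|z_k^\pm|<6\varrho,\ |\xi_i|<6,\ |\mathrm{Im}\,x_i|<6/K\}$, (F1) and Cauchy's estimates give $|\mH_n|\le K^{Cn}$. Compose the rescaled Hamiltonian with the time-one flows of $\e\chi_3$ and $\e^2\chi_4$, which move points by $\lesssim\e$. On the domain with $5$ in place of $6$, and for fixed $K$, the result is analytic in $\e$ on a disc of radius $K^{-C}$. Put $m:=2N+2$. By Taylor's formula in $\e$, the new Hamiltonian is
\[
\om\cdot I+\e^2Z(I,\xi)+P_0+\mR_0,\qquad|P_0|\lesssim\e^3,\quad|\mR_0|\lesssim\e^m,
\]
where $P_0$ is an admissible polynomial of degree at most $m+1$.

\emph{Step 3: higher degrees.} Let $J:=(I-I^0,\xi)$. Since $Z$ is a quadratic form, up to a constant
\[
\om\cdot I+\e^2Z(I,\xi)=\mH_0+\e^2Z(J),\qquad
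\mH_0:=(\om+\e^2AI^0)\cdot I+\e^2\sum_j\xi\cdot c_j\,I_j^0 .
\]
The operator $\{\cdot,\mH_0\}$ multiplies the monomial \eqref{mono} by $-i\,\ell\cdot\Om(v_0)$. Put $\nu:=\e^{1/3}$ and, for $1\le\theta\le5$,
\[
\mD_\theta:=\{|z_k^\pm|<\theta\varrho,\ \ |J|_\infty<\theta\nu,\ \ |\mathrm{Im}\,x_i|<\theta/K\}.
\]
If $\theta'<\theta$, the polydisc of radius $c(\theta-\theta')\nu$ around a point of $\mD_{\theta'}$ lies in $\mD_\theta$. Thus, at the price of a fixed small decrease of $\theta$, sup norms satisfy
\begin{equation}\label{cauchy}
|X_f|\lesssim\nu^{-1}|f|,\qquad|\{f,g\}|\lesssim\nu^{-2}|f|\,|g|.
\end{equation}
We use this a number of times that depends only on $N$, keeping $\theta>4$.

We claim that after $n\le12m$ further transformations the Hamiltonian is
\begin{equation}\label{induct}
\mH_0+\e^2Z(J)+Y_n(J)+P_n+\mR_n,\qquad
|Y_n|\lesssim\e^3,\quad|P_n|\lesssim\e^{3+n/12},\quad|\mR_n|\lesssim\e^m,
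\end{equation}
where $Y_n,P_n$ are real admissible polynomials whose degrees are bounded in terms of $N$ and $n$ alone. We define $d$ as the largest of these bounds.

For $n=0$ take $Y_0=0$. Assume \eqref{induct}, and write $P_n=\sum_\ell P_{n,\ell}$ according to the value of $\ell$. There are $\lesssim1$ terms. Each is bounded by $\sup|P_n|$, because $\mD_\theta$ is invariant under the rotations of the single modes. The term $P_{n,0}$ depends only on $J$. By \eqref{nonres2}, the equation $\{\mH_0,S\}+P_n=P_{n,0}$ has a real admissible polynomial solution with
\[
|S|\lesssim\e^{3/4+n/12},\qquad|X_S|\lesssim\e^{5/12}=\e^{1/12}\nu .
\]
So the flow of $S$ is defined up to time one on a slightly smaller domain. The bracket with $Z(J)$ multiplies each $S_\ell$ by a linear function of $J$. This fact and \eqref{cauchy} give
\[
|\{\e^2Z(J)+Y_n+P_n,S\}|\lesssim(\e^2\nu+\e^3\nu^{-2})\,\e^{3/4+n/12}\lesssim\e^{3+(n+1)/12}.
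\]
Hence the bracket of $\mH_0+\e^2Z+Y_n+P_n$ with $S$ equals $P_{n,0}-P_n$ up to a polynomial $\lesssim\e^{3+(n+1)/12}$. Each further bracket with $S$ gains a factor $\nu^{-2}|S|\lesssim\e^{1/12}$. Expand the composition with the time-one flow of $S$ by Taylor's formula to order $12m$, and put the integral remainder, together with the transformed $\mR_n$, into $\mR_{n+1}$. This proves \eqref{induct} for $n+1$, with $Y_{n+1}=Y_n+P_{n,0}$.

Let $\Phi$ be the composition of all the flows in Steps 2 and 3. It is real, and on $\mD_4$ both $\Phi$ and $\Phi^{-1}$ move points by $\lesssim\e^{5/12}$. On $\mD_3$ their differentials differ from the identity by $\lesssim\e^{1/12}$. The final Hamiltonian is $\mK(J)+\mR$, where $|\mR|\lesssim\e^m$ and the Hessian of $\mK$ is $\lesssim\e^2$. On $\mD_3$ its equations give
\begin{equation}\label{final}
\dot\zeta_k^\pm=\mp i\,\pa_{I_k}\mK(J)\,\zeta_k^\pm+O(\e^{m-1}),\qquad
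\dot x=\pa_\xi\mK(J)+O(\e^{m-1}),\qquad\dot J=O(\e^{m-1}),
\end{equation}
where $\zeta$ denotes the new $z$ variables. The differentials of the error terms are also $O(\e^{m-1})$, in the maximum norm.

\emph{Step 4: dynamics.} Start from $\Phi^{-1}(z^0,x_0,0)$, with $x_0$ real. The solution is real, so by \eqref{final} each $|\zeta_k|$ varies by $O(T\e^{m-1})$. It therefore stays in $\mD_2$ on $[0,T]$. Applying $\Phi$, we obtain the existence of $v$ and the second bound in $(i)$.

Next let $y\in i\R^2$, $|y|\le1/K_0$, and consider the $z$-components on $\{\xi=0\}$. Since $z^0$ is supported in $\Gamma_{K_0}$ and $\tau_y$ preserves the actions, $\tau_yz^0\in\mD_1$. For a given point, the set of complex $y$ that translate it into $\mD_\theta$ is convex. By analytic continuation, the maps $\Phi^{\pm1}$ and the vector field commute with these complex translations. Thus $\tau_y\zeta(0)=\Phi^{-1}(\tau_yz^0)\in\mD_{3/2}$, and $\tau_y\zeta(t)$ solves the first equation in \eqref{final} as long as it lies in $\mD_3$. Its actions are those of $\zeta(t)$, so $\pa_{I_k}\mK$ is real along it. Again the moduli vary by $O(T\e^{m-1})$, and $\tau_y\zeta(t)\in\mD_2$ on $[0,T]$. Therefore $\tau_yz(t)=\Phi(\tau_y\zeta(t))$ has components bounded by $3\varrho$. Optimizing in $y$ gives the first bound in $(i)$.

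Finally, linearize \eqref{final} along one of these trajectories, with $\xi=0$. Let $W$ be a solution and $W_J$ the corresponding variation of $J$. For $t,t'\in[0,T]$,
\[
\sup|W_J|\le C|W(t)|+CT\e^{m-1}\sup|W|,\qquad
|W(t')|\le|W(t)|+T\sup|W_J|+CT\e^{m-1}\sup|W|,
\]
where the second inequality uses that $\pa_{I_k}\mK$ is real. Since $T^2\e^{m-1}=\e$, we get $|W(t')|\le CT|W(t)|$. The same bound holds before the transformation $\Phi$. For $y=0$ and a variation of $x$ alone, it is $(iii)$. For general $y$, it says that $\tau_yU(t',t)\tau_{-y}$ is bounded by $CT$ in the maximum norm of the $z_k^\pm$, where $U$ is the propagator of the linearized effective system. Optimizing in $y$ gives $(ii)$. The factor $K^{1/2}$ comes from passing between $(z_k^+,z_{-k}^-)$ and $(\hat\eta_k,\hat\psi_k)$.
\end{proof}

\begin{lemma}\label{lem:cons}
Let $v$ be as in Proposition \ref{prop:key}. The following holds uniformly on $[0,T]$.
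\begin{itemize}
\item[$(i)$] Given $\sigma_*$, if $\delta_0$ is small enough then $\|\pa_t^iv\|_{\sigma_*}\le\e^{1/2}$ for $0\le i\le\sigma_*$.
\item[$(ii)$] $\|\pa_tv-F(v)\|_1$ is negligible.
\item[$(iii)$] If $g$ is as in Proposition \ref{prop:key}$(ii)$ with $|k|\le K/4$, then $\|\pa_tg-F'(v)g\|_1$ is negligible.
\end{itemize}
\end{lemma}

\begin{proof}
Proposition \ref{prop:key}$(i)$ gives $\|v\|_\sigma\le C_\sigma\e K_0^{\sigma+2}$ for all $\sigma\ge0$. The coefficients of $R$ are bounded by a fixed power of the largest wave vector. So the vector field in \eqref{eff} loses a fixed number of derivatives, uniformly in $K$, and $(i)$ follows by differentiating \eqref{eff} in time.

For $y\in i\R^2$, $|y|\le1/K_0$, we have $\|\tau_yv\|_{7/2}\lesssim\e$ and $\|\tau_yg\|_{7/2}\lesssim Te^{K/(4K_0)}$. By (F1) and analytic continuation in $y$, the $j$-th Fourier coefficients of $F(v)$ and $F'(v)g$ are $\lesssim Te^{(K/4-|j|)/K_0}$. As $K/K_0\ge\e^{-\delta/2}$, the parts with $|j|>K$ are negligible. By \eqref{twohigh}, each term of $X_R(v)$ and of $X_R'(v)g$ contains a coefficient of $v$ or $g$ with wave vector longer than $K/2$. These terms are negligible too.
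\end{proof}

\section{Back to the water waves equations}\label{sec:back}

\subsection{Wave action}

Let $\Psi^p$ denote the pseudodifferential operators of order $p$, scalar or $2\times2$. Homogeneous symbols are understood to be modified near $\xi=0$. Put
\[
\Lambda:=(1-\Delta)^{1/2},\qquad\J:=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\Sigma:=\diag(1,-1).
\]
Let $u(t)$ be any smooth path that is small in $H^{7/2}$, and let $a:=1+\pa_tB+V\cdot\nabla B$. By (F2), the linearized equation $\pa_tw=F'(u)w$ reads
\[
\pa_tw_1=G(\eta)\varphi-\nabla\cdot(Vw_1),\qquad\pa_t\varphi=-V\cdot\nabla\varphi-aw_1
\]
in terms of the good unknown $\varphi:=w_2-Bw_1$ (see \cite{La05}). This holds up to the smoothing operator that removes the mean, and does not require $u$ to be a solution. Define
\[
\mathcal Z:=\begin{pmatrix}1&0\\-B&1\end{pmatrix},\qquad
\mT:=\diag(\Lambda^{-1/4},\Lambda^{1/4})\,\mathcal Z,\qquad
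\mL:=\big(\pa_t\mT+\mT F'(u)\big)\mT^{-1}.
\]
Both $\mT$ and $\mT^{-1}$ belong to $\Psi^{1/4}$. If $\pa_tw=F'(u)w+f$, then $y:=\mT w$ solves $\pa_ty=\mL y+\mT f$. From the system above, $\mL^*\J+\J\mL$ is smoothing. If $a\ge\frac12$, then
\begin{equation}\label{symbL}
\mL=-V\cdot\nabla+\Op(\mu\,\mathsf m)\ \bmod\Psi^0,\qquad
\mu:=\sqrt{a\lambda},\quad
\mathsf m:=\begin{pmatrix}0&\kappa\\-\kappa^{-1}&0\end{pmatrix},\quad
\kappa:=\Big(\frac{\lambda}{a\la\xi\ra}\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:action}
Assume $a\ge\frac12$, and let $\rho\in\N$. There is a self-adjoint $\mA(t)\in\Psi^0$, with $\mA\ge c>0$, such that
\[
\mA-\Op(\diag(\kappa^{-1},\kappa))\in\Psi^{-1/2},\qquad
\pa_t\mA+\mA\mL+\mL^*\mA\in\Psi^{-\rho}.
\]
The constant $c$ and each seminorm are controlled by $\rho$ and by finitely many $(t,x)$-derivatives of $u$. They do not depend on the length of the time interval.
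\end{lemma}

\begin{proof}
We use Taylor's decoupling procedure \cite{Ta}. The matrix $s_0:=\big(\begin{smallmatrix}1&-i\kappa\\1&i\kappa\end{smallmatrix}\big)$ satisfies $s_0\mathsf ms_0^{-1}=i\Sigma$. We claim that for each $n\ge0$ there is $S\in\Op(s_0)+\Psi^{-1/2}$ such that
\begin{equation}\label{decouple}
\pa_tS+S\mL=(\mathsf D+\mathsf R)S\quad\bmod\Psi^{-\rho},
\end{equation}
where $\mathsf D\in-V\cdot\nabla+i\Op(\mu)\Sigma+\Psi^0$ is diagonal and $\mathsf R\in\Psi^{-n/2}$ is off-diagonal. Such an $S$ is elliptic, and $S^{-1}$ will denote a parametrix of sufficiently high finite order.

For $n=0$ take $S=\Op(s_0)$. The claim holds because the commutator with the scalar operator $V\cdot\nabla$ does not increase the order. Given \eqref{decouple}, we can choose an off-diagonal $W\in\Psi^{-(n+1)/2}$ with $[W,i\Op(\mu)\Sigma]+\mathsf R\in\Psi^{-n/2-1}$, since $\mu$ is elliptic of order $\frac12$. Then
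\[
\pa_tW+(1+W)(\mathsf D+\mathsf R)-\mathsf D(1+W)=\pa_tW+[W,\mathsf D]+\mathsf R+W\mathsf R\in\Psi^{-(n+1)/2}.
\]
Replace $S$ by $(1+W)S$, and add the diagonal part of the new error to $\mathsf D$. This proves the claim for $n+1$.

Take $n=2\rho$ and $\mathcal C:=S^{-1}(i\Sigma)S$. Since $\Sigma$ commutes with $\mathsf D$, we have $\pa_t\mathcal C=[\mL,\mathcal C]$ modulo $\Psi^{-\rho}$. Hence $\mA_0:=-\J\mathcal C$ satisfies
\[
\pa_t\mA_0+\mA_0\mL+\mL^*\mA_0=-\J(\pa_t\mathcal C-[\mL,\mathcal C])=0\quad\bmod\Psi^{-\rho},
\]
and so does its adjoint. Modulo order $-\frac12$, its symbol is $-\J\mathsf m=\diag(\kappa^{-1},\kappa)$. By G\aa rding's inequality and interpolation, $\mA:=\frac12(\mA_0+\mA_0^*)+C\Lambda^{-\rho-1}$ is positive definite for large $C$. The added term produces an error in $\Psi^{-\rho}$. The construction has finitely many steps and involves no integration in time, which gives the uniformity.
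\end{proof}

Fix $\rho$ such that $TK^{1/2-\rho}\le\e$. It depends on $N$ and $\delta$, but not on $\delta_0$.

\begin{proposition}\label{prop:lin}
Let $v$ be as in Proposition \ref{prop:key}, with $\delta_0$ small enough. If $w$ is a smooth zero-mean solution of $\pa_tw=F'(v)w+f$ on $[0,T']\subseteq[0,T]$, then
\[
\sup_{[0,T']}\|w\|_{-1/4}\le CT^3\mE,\qquad\mE:=\|w(0)\|_{1/4}+\int_0^{T'}\|f\|_{1/4}\,dt .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:cons}$(i)$, Lemma \ref{lem:action} applies to the path $v$ with constants independent of $\e$. Let $y:=\mT w$ and $Y:=\sup_{[0,T']}\|y\|_0$, so that $\|w\|_{-1/4}\le CY$.

We estimate the low frequencies by duality. Fix $t\le T'$ and $k\in\Gamma_{K/4}$, and let $g$ be as in Proposition \ref{prop:key}$(ii)$. Then $\|g\|_0\le CTK^2$. Since $F'(v)$ is Hamiltonian,
\[
\frac d{dt'}\int\J w\cdot g=\int\J f\cdot g+\int\J w\cdot\big(\pa_{t'}g-F'(v)g\big).
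\]
Integrate over $[0,t]$, use Lemma \ref{lem:cons}$(iii)$, and sum the squares over $k$ and over two basis vectors $g_0$. This gives $\|\Pi_{K/4}w(t)\|_0\le T^2\mE+\e T^{-1}Y$. Consequently
\[
\|y\|_{-\rho}\le C\|w\|_{1/4-\rho}\le C\|\Pi_{K/4}w\|_0+CK^{1/2-\rho}\,Y\le CT^2\mE+C\e T^{-1}Y .
\]
By Lemma \ref{lem:action}, $\frac d{dt}\la\mA y,y\ra\le CY(\|y\|_{-\rho}+\|f\|_{1/4})$. Therefore $Y^2\le C\mE^2+CY(T^3\mE+\e Y)$, which gives $Y\le CT^3\mE$.
\end{proof}

\subsection{Polynomial growth of a high norm}

\begin{lemma}\label{lem:high}
There is $n_0$ such that the following holds for every even $n\ge n_0$ and small $\e$. Let $u$ be a smooth solution of \eqref{WW} on $[0,T']\subseteq[0,T]$, and let $\phi_{t,t'}$ be the flow of $V(u)$. Assume that
\[
\|u(0)\|_{n+3}\le1,\qquad\|u(t)\|_{n+3/2}\le2\e^{1/2},\qquad|\nabla\phi_{t,t'}|\le T^2\qquad\forall\,t,t'\in[0,T'].
\]
Then $\|u(t)\|_{n+7/4}\le T^{C_n}$ on $[0,T']$, where $C_n$ depends only on $n$.
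\end{lemma}

\begin{proof}
The symbolic calculus below is used for a range of orders and Sobolev indices that does not depend on $n$. So it needs a fixed number of $(t,x)$-derivatives of $u$. By the equation, these are $O(\e^{1/2})$ if $n_0$ is large. In particular $a\ge\frac12$.

Let $L:=F'(u)$ and $U:=\Delta^{n/2}u$. Translation invariance gives $F''(u)[\pa_iu,\cdot]=[\pa_i,L]$. By the chain rule,
\[
\pa_tU=LU+L_1U+f,\qquad L_1:=n\sum_i[\pa_i,L]\,\pa_i\Delta^{-1},
\]
where $f$ is a sum of terms $F^{(p)}(u)[\pa^{\alpha_1}u,\dots,\pa^{\alpha_p}u]$ with all $|\alpha_i|\le n-2$. By (F1), $\|f\|_{5/2}\le C$.

The principal symbol of $L$ is $l=-iV\cdot\xi+\lambda\,\mathcal Z^{-1}E\mathcal Z$, with $E:=\big(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\big)$. That of $L_1\in\Psi^0$ is $-in\,\mathfrak d\,l$, where $\mathfrak d:=|\xi|^{-2}\xi\cdot\nabla_x$. One computes
\[
\mathcal Z(\mathfrak d\,l)\mathcal Z^{-1}=-i\,\mathfrak d(V\cdot\xi)+(\mathfrak d\lambda)E-\lambda(\mathfrak dB)\Sigma .
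\]
Conjugation by $\diag(\Lambda^{-1/4},\Lambda^{1/4})$ lowers the order of the upper right entry by $\frac12$ and maps $\Psi^{-1}$ into $\Psi^{-1/2}$. Thus $y:=\mT U$ solves
\[
\pa_ty=\mL y+\Op(-n\,\mathfrak s+i\,\mathfrak b\,\Sigma)y+\mathsf Ry+\mT f,\qquad\mathsf R\in\Psi^{-1/2},
\]
where $\mathfrak s:=\mathfrak d(V\cdot\xi)$ and $\mathfrak b:=n\lambda\,\mathfrak dB$ are real symbols of order zero.

We remove $\mathfrak s$ by a weight. Define
\[
\mathcal X:=\pa_t+V\cdot\nabla_x-\nabla_x(V\cdot\xi)\cdot\nabla_\xi,\qquad
\xi_0:=\big[\nabla\phi_{t,0}(\phi_{0,t}(x))\big]^{\mathsf T}\xi,\qquad
q:=|\xi|^{-n}|\xi_0|^{n+2}.
\]
Then $\mathcal X\xi_0=0$ and $\mathcal X|\xi|=-\mathfrak s|\xi|$, so $\mathcal Xq=n\,\mathfrak s\,q$. Each higher $x$-derivative of $\phi_{t,t'}$ solves the variational equation with a source that is polynomial in the lower derivatives. By induction, those we need are bounded by $T^C$. Hence $q$ and $1/q$ are symbols of orders $2$ and $-2$, with the relevant seminorms bounded by $T^C$. Setting $\tilde y:=\Op(q)y$, we obtain
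\begin{equation}\label{ell}
\|y\|_2\le T^C(\|\tilde y\|_0+\|y\|_1).
\end{equation}
Since $q$ is scalar, \eqref{symbL} gives $\pa_t\Op(q)+[\Op(q),\mL]=\Op(\mathcal Xq)$ modulo $\Psi^{3/2}$. Therefore
\[
\big\|\pa_t\tilde y-\mL\tilde y-i\Op(\mathfrak b)\Sigma\tilde y\big\|_0\le T^C(\|y\|_{3/2}+1).
\]
Let $\mA$ be given by Lemma \ref{lem:action} for the path $u$, with $\rho=1$. Its principal symbol is real and diagonal, so the self-adjoint part of $i\mA\Op(\mathfrak b)\Sigma$ is in $\Psi^{-1/2}$. Hence
\[
\tfrac d{dt}\la\mA\tilde y,\tilde y\ra\le T^C\|y\|_2(\|y\|_{3/2}+1).
\]
By assumption $\|y(0)\|_2\le C$ and $\|y\|_1\le C\|u\|_{n+5/4}\le C$. Interpolation gives $\|y\|_{3/2}\le C\|y\|_2^{1/2}$. Integrating in time and using \eqref{ell}, we find that $Y:=\sup\|y\|_2$ satisfies $Y^2\le T^C(1+Y^{3/2})$. So $Y\le T^{C'}$, and $\|u\|_{n+7/4}\le CY$ concludes the proof.
\end{proof}

\subsection{Proof of the main result}

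\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $d,\delta$ as in Section \ref{sec:low}, and $\rho$ as in Proposition \ref{prop:lin}. Fix an even $n\ge\max\{n_0,\sigma_1,r+3,6\}$. Choose $\delta_0$ so small that Proposition \ref{prop:lin} holds, Lemma \ref{lem:cons}$(i)$ holds with $\sigma_*\ge n+2$, and $K_0^{2(r+3)}\le\e^{-1/20}$. The index $s$ is taken large in terms of these choices.

$(i)$ Let $v_0:=\Pi_{K_0}u_0$. The polynomial bound on $M_{kj}$ gives $|\Om_k(v_0)-\Om_k(u_0)|\lesssim\e^2K_0^{-s}$ for $k\in\Gamma_K$ and $s$ large. So \eqref{nonres} implies \eqref{nonres2}, and Proposition \ref{prop:key} provides $v$.

Suppose first that $u_0$ is smooth, and let $w:=u-v$. Then $\|w(0)\|_\sigma\le K_0^{\sigma-s}$ for $\sigma\le s$. We show that, on any interval $[0,T']\subseteq[0,T]$ where $u$ exists,
\begin{equation}\label{boot}
\sup_{[0,T']}\|w\|_{n+3/2}\le T^{-6}\quad\Longrightarrow\quad\sup_{[0,T']}\|w\|_{n+3/2}\le\tfrac12T^{-6}.
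\end{equation}

\emph{The weak norm.} We have $\pa_tw=F'(v)w+f$, with
\[
f=\big[F(v+w)-F(v)-F'(v)w\big]+\big[F(v)-\pa_tv\big].
\]
The second bracket is negligible by Lemma \ref{lem:cons}$(ii)$. By (F1), the $H^{1/4}$ norm of the first is at most
\[
C\|w\|_{7/2}^2\le C\|w\|_{29/4}\|w\|_{-1/4}\le CT^{-6}\|w\|_{-1/4}.
\]
Its contribution to the estimate of Proposition \ref{prop:lin} is absorbed by the left-hand side, and we get
\begin{equation}\label{weak}
\sup_{[0,T']}\|w\|_{-1/4}\le CT^3K_0^{1/4-s}.
\end{equation}

\emph{The high norm.} By (F1), $\|V(u)-V(v)\|_{C^1}\le CT^{-6}$ and $\|V(v)\|_{C^2}\le C$. The difference $X(t):=\phi^u_{t,t'}(x)-\phi^v_{t,t'}(x)$, computed in $\R^2$, solves the variational equation of $\phi^v$ with a source $O(T^{-6}+|X|^2)$. Proposition \ref{prop:key}$(iii)$ and Duhamel's formula give $\sup|X|\le CT^2(T^{-6}+\sup|X|^2)$. By continuity, $|X|\le CT^{-4}$. The coefficients of the two variational equations then differ by $O(T^{-4})$, and Duhamel's formula gives $|\nabla\phi^u_{t,t'}|\le CT$. So Lemma \ref{lem:high} applies, and
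\begin{equation}\label{strong}
\sup_{[0,T']}\|w\|_{n+7/4}\le2T^{C_n}.
\end{equation}

\emph{Conclusion.} Interpolating \eqref{weak} and \eqref{strong}, with $\theta:=1/(4n+8)$, we obtain
\[
\|w\|_{n+3/2}\le CT^{3+C_n}K_0^{-\theta(s-1/4)}.
\]
For $s$ large this proves \eqref{boot}. By (F4) and continuity, $u$ exists on $[0,T]$ and $\|u-v\|_{n+3/2}\le T^{-6}$ there. Now apply Proposition \ref{prop:key}$(i)$, using the second bound for $|k|\le K_0^2$ and the first for $|k|>K_0^2$. It yields
\[
\la k\ra^{r+3}\big||z_k(u(t))|-|z_k(u_0)|\big|\le\e^{5/4}\qquad\forall k,
\]
which implies both inequalities in \eqref{concl}.

If $u_0$ is only in $H^s$, we apply the argument to the smooth data $\Pi_{K'}u_0$, $K'\ge K_0$, which all have the same $v_0$. The solutions are bounded in $H^{n+3/2}$, and their time derivatives in $H^{n+1/2}$. As $K'\to\infty$, a subsequence converges in $C([0,T],H^n)$ to a solution satisfying \eqref{concl}. It is unique by (F4).

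$(ii)$ Let $\ell\in\mI(d,K)$. The function $\e^{-2}\ell\cdot\Om(\e f_\zeta)$ is affine in $(|\zeta_1|^2,|\zeta_2|^2)$. By Proposition \ref{prop:arith}$(c)$, one of its two slopes has modulus at least $K^{-C_d}$. Moreover $\#\mI(d,K)\le K^C$. Hence, for all $\gamma>0$ and $R_0\ge1$,
\begin{equation}\label{meas}
\Big|\Big\{|\zeta|\le R_0:\min_{\ell\in\mI(d,K)}|\ell\cdot\Om(\e f_\zeta)|<\gamma\e^2\Big\}\Big|\le R_0^2K^{C}\gamma ,
\end{equation}
with $C$ independent of $f$. The condition $\|f_\zeta\|_s\le1$ bounds $|\zeta|$ by a constant. Taking $\gamma=\e^{1/4}$ proves $(ii)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use the theorem with $N+1$ in place of $N$. If $\|f\|_s\le R_0$, we apply it to $\e f$ with $R_0\e$ in place of $\e$.

$(a)$ Once the other coefficients are fixed, the excluded values of $\zeta$ with $\|f_\zeta\|_s\le R_0$ have measure at most $R_0^4(R_0\e)^{1/5}$. Their conditional probability therefore tends to $0$. We conclude by dominated convergence, and then let $R_0\to\infty$.

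$(b)$ The proof of \eqref{meas} applies equally to $m_\ell(\zeta):=\sum_{k,j}\ell_kM_{kj}|z_j(f_\zeta)|^2$. By the Borel--Cantelli lemma, for almost every $\zeta$ one has $|m_\ell(\zeta)|\ge c(\zeta)K^{-C}$ for all $K\ge2$ and $\ell\in\mI(d,K)$, with $C$ independent of $f,\zeta$. If $\ell\cdot\om=0$, this gives \eqref{nonres} for all small $\e$. If $\ell\cdot\om\neq0$, then \eqref{nonres} follows from Proposition \ref{prop:arith}$(d)$, since the correction to $\ell\cdot\om$ is $\lesssim R_0^2\e^2$.
\end{proof}

\section{Appendix. Normal form coefficients and small divisors}\label{sec:app}

Here we prove Proposition \ref{prop:arith}. We identify a wave vector with its integer coordinates, and regard all quantities as functions of $h$ and of $\sg:=(|e_1|^2,e_1\cdot e_2,|e_2|^2)$, which ranges over a convex open cone of $\R^3$. Scalar products of wave vectors are linear forms in $\sg$ with integer coefficients.

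\subsection{The frequency shifts}

With $G_0:=G(0)$, whose symbol is $\om_k^2$, the expansion of $G(\eta)$ (see \cite{CS,La13}) gives
\[
H_3=\frac12\int\eta\big(|\nabla\psi|^2-(G_0\psi)^2\big),\qquad
H_4=\frac12\int\Big[(\eta G_0\psi)\,G_0(\eta G_0\psi)+\eta^2\,G_0\psi\,\Delta\psi\Big].
\]
By \eqref{defQ}, each $A_{kj}$ is therefore a rational function of $\sg,\om_k,\om_j,\om_{k\pm j}$ whose form does not depend on $h$. It has bounded degree. Its numerator has integer coefficients of polynomial size in $k,j$, and its denominator is a fixed integer times a product of frequencies and cubic divisors. The same is true of $M_{kj}$.

Let $k,j$ be nonparallel, and set $\alpha:=\om_k$, $\beta:=\om_j$,
\[
\sigma_\pm:=\alpha\pm\beta,\quad\gamma_\pm:=\om_{k\pm j},\quad
E_\pm:=\frac{k\cdot j}{\alpha\beta}\pm\alpha\beta,\quad
F_\pm:=(k\pm j)\cdot\Big(\frac k\alpha+\frac j\beta\Big)-\gamma_\pm^2\sigma_\pm .
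\]
Inserting a sum of two waves \eqref{wave} in $H_4$ and averaging over the phases, one finds that $I_kI_j$ has the coefficient $\frac{\alpha\beta}4(\sum_\pm\sigma_\pm^2\gamma_\pm^2-2|k|^2-2|j|^2)$. In $H_3$, the monomials $z_kz_j\bar z_{k+j}$ and $z_kz_jz_{-k-j}$ have the coefficients
\[
b=(\alpha\beta\gamma_+/8)^{1/2}(E_++F_+/\gamma_+),\qquad b'=(\alpha\beta\gamma_+/8)^{1/2}(E_+-F_+/\gamma_+).
\]
With their conjugates, they contribute $-b^2/(\gamma_+-\sigma_+)-b'^2/(\gamma_++\sigma_+)$ to $A_{kj}$. The monomials containing $z_k\bar z_j$ give the same expression with the index $-$. Adding up,
\begin{equation}\label{Agen}
A_{kj}=\frac{\alpha\beta}4\Big[-2|k|^2-2|j|^2+\sum_\pm\Big(\sigma_\pm^2\gamma_\pm^2-E_\pm^2-\frac{(F_\pm+\sigma_\pm E_\pm)^2}{\gamma_\pm^2-\sigma_\pm^2}\Big)\Big].
\end{equation}
If $h=\infty$, then $F_\pm+\sigma_\pm E_\pm=\sigma_\pm\big(\sigma_\pm^2-\gamma_\pm^2+2\frac{k\cdot j}{\alpha\beta}\mp2\alpha\beta\big)$, and we recover the classical formula (see \cite{LHP,Za99})
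\begin{equation}\label{Adeep}
A_{kj}=2(\alpha^2+\beta^2)\,k\cdot j-\frac{(k\cdot j)^2+3\alpha^4\beta^4}{2\alpha\beta}
-\sum_\pm\frac{(\alpha\pm\beta)^2\,(k\cdot j\mp\alpha^2\beta^2)^2}{\alpha\beta\,\big(|k\pm j|-(\alpha\pm\beta)^2\big)} .
\end{equation}

For $h=\infty$, $\om_k$ is the fourth root of the linear form $\sg\mapsto|k|^2$, and two such forms are proportional only if the vectors are parallel. Given finitely many wave vectors and a vector $p\ne0$, we can continue analytically along a loop in $\C^3$ that winds once around the plane $\{|p|^2=0\}$ and around none of the other planes. This operation, denoted by $\mathfrak m_p$, multiplies $\om_k$ by $i$ if $k\parallel p$, fixes $\sg$ and the other $\om_k$, and preserves rational identities.

\begin{lemma}\label{lem:twist}
Let $h=\infty$ and $j\in\Gamma\setminus\{0\}$. If $\ell$ has finite support not contained in $\R j$, then $\sum_k\ell_kM_{kj}$ is not identically zero as a function of $\sg$.
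\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of $k\nparallel j$ with $(\ell_k,\ell_{-k})\ne(0,0)$. Using a fixed Euclidean structure, define the slope of $k\nparallel j$ as $(k\cdot j)/\det(k,j)$. One of $k\pm j$ has a larger slope than $k$. Choose $p$ of maximal slope among the vectors $k\pm j$, $k\in\mathcal S$. Then $p$ is parallel neither to $j$ nor to any element of $\mathcal S$. As $\mathcal S=-\mathcal S$, the set $\mathcal S_p:=\{k\in\mathcal S:k+j\parallel p\}$ is not empty. Its elements lie on a line that misses the origin, so they are pairwise nonparallel.

Suppose that $\sum_k\ell_kM_{kj}\equiv0$, and apply $1-\mathfrak m_p$. This kills the terms $k\cdot c_j$, the $A_{kj}$ with $k\parallel j$, and all the terms in \eqref{Adeep} except the last fractions with $k\pm j\parallel p$. In those, $\mathfrak m_p$ changes the sign of $|k\pm j|$. We obtain $\sum_{k\in\mathcal S_p}|k+j|\,f_k(\om_k)\equiv0$, where
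\[
f_k(\alpha):=\frac{(k\cdot j-\alpha^2\beta^2)^2}{\alpha}\sum_\pm\frac{\ell_{\pm k}\,(\alpha\pm\beta)^2}{|k+j|^2-(\alpha\pm\beta)^4}.
\]
Fix $k\in\mathcal S_p$ and apply $1-\mathfrak m_k$. It follows that $f_k(\alpha)=f_k(i\alpha)$. The quantities $\alpha,\beta$ and $t:=k\cdot j$ are local coordinates for $\sg$, and
\[
|k+j|^2-(\alpha\pm\beta)^4=2\big(t-3\alpha^2\beta^2\mp2\alpha\beta(\alpha^2+\beta^2)\big).
\]
So we have an identity between rational functions of $(\alpha,\beta,t)$. Take $\alpha=2$, $\beta=1$. The left-hand side has a pole at $t=32$ if $\ell_k\ne0$, and at $t=-8$ if $\ell_{-k}\ne0$. The right-hand side can have poles only at $t=-12\pm12i$. This contradicts $k\in\mathcal S$.
\end{proof}

\subsection{Diophantine estimates}

Let $K\ge2$. An \emph{expression of size $(d,K)$} is a function $f(h)=P(\sg,\om_{k_1},\dots,\om_{k_d})$, where $k_i\in\Gamma_K$ and $P$ is an integer polynomial of degree at most $d$ with coefficients bounded by $K^d$.

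\begin{lemma}\label{lem:dio}
For almost every $\sg$, the following holds for $h=\infty$ and for almost every $h<\infty$. For each $d$ there is $C$ such that every expression of size $(d,K)$ with $f(\infty)\ne0$ satisfies $|f(h)|\ge K^{-C}$.
\end{lemma}

\begin{proof}
We use the following observation twice. The lowest nonzero coefficient of a monic polynomial is, up to sign, the product of its nonzero roots. Hence, if the degree is bounded, the roots are at most $K^C$ and the nonzero coefficients are at least $K^{-C}$ in modulus, then the nonzero roots are at least $K^{-C'}$.

\emph{Infinite depth.} If $P\ne0$ is an integer polynomial of degree at most $d$, the set $\{|P(\sg)|\le\gamma\}$ has measure $O(\gamma^{1/d})$ in any fixed ball, by Remez's inequality. By the Borel--Cantelli lemma, for almost every $\sg$ all such polynomials with coefficients bounded by $K$ satisfy $|P(\sg)|\ge K^{-C}$, with $C=C(d,\sg)$. Fix such a $\sg$. The number $f(\infty)$ is a root of
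\[
\prod_{n\in\{0,1,2,3\}^d}\Big(X-P\big(\sg,i^{n_1}|k_1|^{1/2},\dots,i^{n_d}|k_d|^{1/2}\big)\Big).
\]
The coefficients are integer polynomials in $\sg$, of bounded degree and with coefficients at most $K^C$. The observation gives the result for $h=\infty$.

\emph{Exponential sums.} Consider a sum $E(h)=\sum_{n\le d}b_ne^{-\mu_nh}\not\equiv0$, where $b_n,\mu_n$ are values at $h=\infty$ of expressions of size $(d,K)$ and $0\le\mu_n\le d\log K$. After merging equal exponents and discarding zero terms, all $|b_n|$ and $|\mu_n-\mu_{n'}|$, $n\neq n'$, are at least $K^{-C}$. Applying $\prod_{n\ge2}(\pa_h+\mu_n)$ shows that $\max_{i<d}|E^{(i)}(h)|\ge K^{-C}$ on any fixed compact interval. The derivatives up to order $d$ are at most $K^C$ there. So the interval splits into $K^C$ pieces, on each of which one derivative of order less than $d$ stays above $K^{-C}$ in modulus. The van der Corput sublevel estimate then gives $|\{|E|\le\gamma\}|\le K^C\gamma^{1/d}$. There are at most $K^C$ such sums. By the Borel--Cantelli lemma, for almost every $h$ they all satisfy $|E(h)|\ge K^{-C}$.

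\emph{Finite depth.} For $L\ge\log K$, let $f_L$ be obtained from $f$ by replacing $\om_{k_i}$ with $|k_i|^{1/2}$ whenever $|k_i|>L$. It is analytic in $h$ and tends to $f(\infty)\ne0$ as $h\to\infty$. There are countably many such functions, so we may assume that none vanishes at $h$. For $|k_i|\le L$ put
\[
q_i:=e^{-2h|k_i|},\qquad w_i:=(1+q_i)\,\om_{k_i},\qquad\text{so that}\quad w_i^2=|k_i|(1-q_i^2).
\]
Then $f_L\prod_i(1+q_i)^d$ is an integer polynomial in $\sg$ and the $|k_i|^{1/2},q_i,w_i$. Taking the product over all sign changes of the $w_i$, we see that it is a root of a monic polynomial whose coefficients are exponential sums as above, with $(d,K)$ replaced by $(d',e^L)$ and $d'$ depending only on $d$. The observation gives $|f_L(h)|\ge e^{-C_1L}$.

Enlarging $C_1$, we also have $|f(h)-f_L(h)|\le e^{C_1L-2hC_2L}$ whenever $C_2>1$ and no $|k_i|$ lies in $(L,C_2L]$. Fix $C_2>1$ with $2hC_2\ge2C_1+1$. One of the $d+1$ values $L=C_2^n\log K$, $0\le n\le d$, has this property. For that value, $|f(h)|\ge\frac12e^{-C_1L}\ge K^{-C}$.
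\end{proof}

\subsection{Four-wave resonances and proof of Proposition \ref{prop:arith}}

The scaling $(e_1,e_2,h)\mapsto(te_1,te_2,h/t)$ multiplies the $\om_k$ by $t^{1/2}$, and the $M_{kj}$ and the coefficients of $Q$ by $t^3$. It therefore preserves $(a)$--$(d)$. By Fubini's theorem and this scaling, it suffices to treat almost every $\sg$, with $h=\infty$ or almost every $h<\infty$.

We take $\sg,h$ as in Lemma \ref{lem:dio}. Removing another null set of $\sg$, we may assume that an expression vanishes at $(\sg,\infty)$ only if it vanishes identically in $\sg$ for $h=\infty$. Then $(a)$ and $(d)$ follow from Lemma \ref{lem:dio}. For $(c)$, choose $j\in\{e_1,e_2\}$ so that the support of $\ell$ is not contained in $\R j$. Multiplying $\sum_k\ell_kM_{kj}$ by its denominators, which are nonzero by \eqref{three} and at most $K^C$, gives an expression of size $(d',CK)$. Its value at $h=\infty$ is nonzero by Lemma \ref{lem:twist}, and Lemma \ref{lem:dio} gives $(c)$.

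Lemma \ref{lem:dio} also proves $(b)$, unless the divisor vanishes identically for $h=\infty$. In that case, applying the operations $\mathfrak m_p$, we see that it vanishes on each line through the origin separately. If there are two lines, each carries two wave vectors and the momentum vanishes on each, so $\ell=0$. Thus the four wave vectors are parallel, and we identify them with real numbers. By strict subadditivity of the square root, the monomial is $z_{k_1}z_{k_2}\bar z_{k_3}\bar z_{k_4}$, with
\[
k_1+k_2=k_3+k_4,\qquad\alpha_1+\alpha_2=\alpha_3+\alpha_4,\qquad\alpha_i:=|k_i|^{1/2}.
\]
The coefficient of this monomial in $Q$ involves only modes on the same line, so it is that of two-dimensional water waves. By the theorem of Dyachenko--Zakharov \cite{DZ} and Craig--Worfolk \cite{CW} (see also \cite{BFP}), \emph{in infinite depth this coefficient is zero whenever $\{k_1,k_2\}\ne\{k_3,k_4\}$}. This proves $(b)$ for $h=\infty$.

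Let $h<\infty$. If an even number of the $k_i$ is negative, the two equations force $\{k_1,k_2\}=\{k_3,k_4\}$. Up to symmetries we may therefore assume $k_1<0<k_2,k_3,k_4$, and the equations give
\begin{equation}\label{BF}
\frac1{\alpha_1}=\frac1{\alpha_3}+\frac1{\alpha_4},\qquad\alpha_1<\alpha_3,\alpha_4<\alpha_2 .
\end{equation}
Write $k_i=n_ip$, where $p$ generates the lattice points on the line. Square roots of distinct squarefree integers are linearly independent over $\mathbb Q$, so all $|n_i|$ have the same squarefree part. Hence $\alpha_i\ge\alpha_1+|p|^{1/2}\ge\alpha_1+c$ for $i=2,3,4$. By \eqref{BF}, only finitely many quartets have $\alpha_1$ below a given bound.

Since $\om_k=|k|^{1/2}(1-e^{-2h|k|}+O(e^{-4h|k|}))$, the divisor in depth $h$ is
\[
\om_{k_1}+\om_{k_2}-\om_{k_3}-\om_{k_4}=-\alpha_1e^{-2h|k_1|}(1+o(1)),
\]
both as $\alpha_1\to\infty$ for fixed $h$, and as $h\to\infty$ for a fixed quartet. By the second limit and analyticity, none of these divisors vanishes when $h$ is outside a countable set. By the first, they are then all at least $c\,e^{-2h|k_1|}$ in modulus.

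The coefficient depends on $h$ only through the frequencies of $k_1,\dots,k_4$, $k_3+k_4$, $k_3-k_1$ and $k_4-k_1$. All these vectors have length at least $|k_1|$, and the denominators are bounded below by \eqref{three}. So the coefficient differs from its value at $h=\infty$, which is zero, by at most $K^Ce^{-2h|k_1|}$. This proves $(b)$ and completes the proof of Proposition \ref{prop:arith}.\qed

\end{document}
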